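\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Co}[Th]{Corollary}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Rm}[Th]{Remark}
\newtheorem{ThI}{Theorem}
\newtheorem{CoI}[ThI]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\pf}[1]{\par\smallskip\noindent{\bf Proof of #1.}}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\br}{br}

\title[Lagrangians without critical spheres]{Non-existence of Constant Mean Curvature Spheres and of Critical Spheres for Conformally Invariant Lagrangians}
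\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the existence of non-constant critical points $u\colon S^2\to\NN$ of the conformally invariant Lagrangians
\[
\LL(u)=\int_{S^2}\frac12|du|^2\,dvol+u^*\alpha ,
\]
and the closely related existence of constant mean curvature spheres. Min-max methods give such spheres for almost every value of the coupling constant. Our first main result shows that exceptional values do occur. For all $H>0$ and $k>H^2$ there is a smooth metric on $S^3$, and on every closed oriented three-manifold, with sectional curvature at least $-k$ and with no branched immersed two-sphere of constant mean curvature $H$. By a theorem of Cheng and Zhou the threshold $H^2$ is optimal. Our second main result is that every closed oriented Riemannian three-manifold, the round $S^3$ included, carries a two-form $\alpha$ for which $\LL$ is non-negative and has no non-constant critical sphere. We also give homogeneous examples in every higher dimension. Thus the Sacks--Uhlenbeck existence theorem does not extend to general conformally invariant Lagrangians.
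\end{abstract}

\maketitle

\section*{Introduction}

In \cite{DLGR}, F.~Da Lio, M.~Gianocca and T.~Rivi\`ere proved that Morse index plus nullity is upper semi-continuous under bubble tree convergence for the Lagrangians
\begin{equation}\label{Lag}
\LL(u)=\int_\Sigma\frac12|du|^2\,dvol+u^*\alpha .
\end{equation}
Here $\Sigma$ is a closed Riemann surface, $u$ takes values in a closed Riemannian manifold $(\NN,g)$, and $\alpha$ is a two-form on $\NN$. In \cite{DLG}, Da Lio and Gianocca obtained the same property for the Ginzburg--Landau relaxation when $\alpha=0$ and $\NN$ is a round sphere, and they proposed to relax all the Lagrangians \eqref{Lag} in this way. The purpose of such relaxations, as stressed in \cite{DLG}, is to answer a more basic question:
\begin{center}
\emph{does $\LL$ have a non-constant critical point?}
\end{center}
In a conformal coordinate $z=x_1+ix_2$ the Euler--Lagrange equation reads
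\begin{equation}\label{EL}
\langle\nabla_1\partial_1u+\nabla_2\partial_2u,\,\cdot\,\rangle=d\alpha(\,\cdot\,,\partial_1u,\partial_2u).
\end{equation}
The right-hand side vanishes for maps of rank one. If $\Sigma$ has positive genus, one therefore gets a solution by composing a non-constant harmonic map $\Sigma\to S^1$ with a closed geodesic. The essential case is $\Sigma=S^2$, and its solutions are also the bubbles of the theory. For $\alpha=0$, J.~Sacks and K.~Uhlenbeck \cite{SaUh} proved that a non-constant solution on $S^2$ exists whenever $\NN$ is not aspherical. For general $\alpha$ a bound on $\LL$ need not bound the Dirichlet energy. R.~Gao and M.~Zhu \cite{GaZh} showed that, if $\pi_1(\NN)$ is finite, a non-constant critical sphere exists for \emph{almost every} multiple of $\alpha$.

The classical instance of the problem is three-dimensional. If $\NN^3$ is oriented and $d\alpha=-2H\,vol_g$, then \eqref{EL} is the prescribed mean curvature equation
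\begin{equation}\label{Heq}
\nabla_1\partial_1u+\nabla_2\partial_2u=-2H(u)\,\partial_1u\times\partial_2u .
\end{equation}
This equation makes sense for every smooth function $H$. When $H$ is a non-zero constant, $\alpha$ exists only locally, and the last term of \eqref{Lag} becomes a multiple of the enclosed volume. We call \emph{$H$-surface} a non-constant, weakly conformal solution of \eqref{Heq} on a connected Riemann surface, and \emph{$H$-sphere} an $H$-surface defined on $S^2$. These are the branched immersions with mean curvature $H$, where $H$ is the average of the principal curvatures. D.~R.~Cheng and X.~Zhou proved the following.\footnote{In \cite{ChZh} the mean curvature is the sum of the principal curvatures. We have converted the constant.}

\begin{ThI}[\cite{ChZh}]\label{thCZ}
Let $g$ be a Riemannian metric on $S^3$. For almost every constant $H>0$, and for every constant $H>0$ such that $\mathrm{Ric}_g>-2H^2g$, there is an $H$-sphere in $(S^3,g)$ of Morse index at most one.
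\end{ThI}

The exceptional null set comes from the monotonicity method of M.~Struwe \cite{Str}. It is also present in the recent work of F.~Gaia and X.~Li \cite{GaLi} on surfaces of controlled genus. Several results suggest that it could be an artefact of the method. By Theorem \ref{thCZ} it is empty in positive curvature, the setting of a conjecture of H.~Rosenberg and G.~Smith \cite{RoSm}. It is empty for all homogeneous metrics on $S^3$, by W.~Meeks, P.~Mira, J.~P\'erez and A.~Ros \cite{MMPR}. It also disappears if the genus is left free, by X.~Zhou and J.~Zhu \cite{ZhZh}. To our knowledge it has remained open whether every Riemannian three-sphere contains an $H$-sphere for every $H$.

Our two main results give a negative answer to this question and to the existence question for \eqref{Lag}.

\begin{ThI}\label{thCMC}
Let $\NN$ be a closed, connected, oriented three-manifold, for instance $S^3$. Let $H>0$ and $k>H^2$ be constants. Then there is a smooth metric $g$ on $\NN$, with sectional curvature at least $-k$, such that $(\NN,g)$ contains no $H$-sphere.
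\end{ThI}

No assumption is made on the area, the index, the self-intersections or the branch points of the sphere. Both parts of Theorem \ref{thCZ} are therefore sharp: the word ``almost'' cannot be removed, and the constant $2$ cannot be increased. For $k\neq H^2$, all metrics on $S^3$ with $\mathrm{Ric}_g\ge-2kg$ contain an $H$-sphere if and only if $k<H^2$.

In the second result the metric is arbitrary and the form $\alpha$ is globally defined.

\begin{ThI}\label{thLag}
Let $(\NN,g)$ be a closed oriented Riemannian three-manifold, for instance the round $S^3$. There is a smooth two-form $\alpha$ with $|\alpha|\equiv1$ such that every critical point of $\LL$ in $W^{1,2}(S^2,\NN)$ is constant.
\end{ThI}

Since $|\alpha|\equiv1$, this Lagrangian is non-negative, and it controls the Dirichlet energy as soon as $\alpha$ is multiplied by a number in $[0,1)$. Existence thus fails at the first value of the coupling at which coercivity is lost. In higher dimensions this happens even for homogeneous, and hence real analytic, data.

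\begin{ThI}\label{thHom}
Let $\NN$ be $S^3\times S^3$, or $S^3\times T^{n-3}$ with $n\ge4$, with the standard product metric. There is a two-form $\alpha$ with $|\alpha|\equiv 1$, invariant under a transitive group of isometries, such that every critical point of $\LL$ in $W^{1,2}(S^2,\NN)$ is constant.
\end{ThI}

For these Lagrangians every bubble tree over $S^2$ is trivial, whichever relaxation it comes from. We record two further consequences. The first shows that the energy bound assumed in bubble tree analysis cannot be replaced by a bound on the Morse index.

\begin{CoI}\label{coComp}
\begin{enumerate}
\item[i)] Let $g$ be a metric on $S^3$ given by Theorem \ref{thCMC}. There are $H_j$-spheres of index at most one with $H_j\to H$, and the areas of any sequence of $H_j$-spheres with $H_j\to H$ tend to infinity.
\item[ii)] Let $\LL$ be given by Theorem \ref{thLag} or \ref{thHom}, and let $\Sigma$ be a closed Riemann surface. Every sequence of critical points of $\LL$ on $\Sigma$ with bounded Dirichlet energy has a smoothly convergent subsequence.
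\end{enumerate}
\end{CoI}

\medskip
\textbf{Discussion.} In Theorems \ref{thCMC} and \ref{thLag} we show that every closed $H$-surface has non-positive total curvature. Two mechanisms can force this.

The first is a foliation whose leaves have mean curvature $H$. A contact between an $H$-surface and a leaf with the same orientation has negative index, and this bounds the degree of the Gauss map. Such counts go back to H.~Hopf \cite{Hop}. They appear in the work of W.~Thurston \cite{Thu3} and J.~Hass \cite{Has} on surfaces in foliated manifolds, and in that of J.~G\'alvez and P.~Mira \cite{GaMi} on uniqueness of spheres. Since $H$ is allowed to be non-zero, the foliation need not be taut, and this gives Theorem \ref{thLag}. By the divergence theorem, however, a closed manifold has no foliation with constant mean curvature $H\ne0$. The second mechanism is the Gauss equation, which applies where the sectional curvature is at most $-H^2$. It can hold everywhere only on an aspherical manifold.

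To prove Theorem \ref{thCMC} we use the second mechanism on a hyperbolic knot complement, and the first on a solid torus which replaces the end of its cusp. The solid torus carries two Reeb foliations with constant mean curvature. Reeb components with this property were used by Meeks and P\'erez \cite{MePe}, and the form of the filling metric is familiar from the Gromov--Thurston $2\pi$-theorem (see \cite{BlHo}). The main difficulty is that an $H$-surface may pass from one region to the other in an arbitrary way, so that the estimate in the solid torus leaves a boundary term of unknown sign. We cancel this term exactly with a one-form built from the flux of the translation invariant $H$-surfaces of the cusp. The key step is the point-wise identity of Lemma \ref{lmflux}.

\medskip
\textbf{Further directions.} The borderline case $k=H^2$ is covered neither by Theorem \ref{thCZ} nor by Theorem \ref{thCMC}. Our metrics contain stable tori of mean curvature $H$, and such tori cannot exist if the scalar curvature is larger than $-6H^2$. It is natural to ask whether this condition already yields an $H$-sphere. We also do not know whether Theorem \ref{thLag} holds for the round $S^n$ with $n\ge4$.

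\section{Preliminaries and notation}

All manifolds, metrics and forms are smooth. By \cite{Riv}, weak $W^{1,2}$ solutions of \eqref{EL} and of \eqref{Heq} are continuous, and hence smooth. Up to the end of Section \ref{secmain}, $(\NN,g)$ is an oriented three-manifold and $\times$ is its vector product. We write $J$ for the complex structure of $\Sigma$, and $*\omega=-\omega\circ J$ for one-forms $\omega$. Functions and forms on $\NN$ are identified with their pull-backs by $u$.

Let $u$ be an $H$-surface. Where $du\neq0$, we denote by $\nu$ the unit vector in the direction of $\partial_1u\times\partial_2u$, by $d\mu$ and $K$ the area form and the Gauss curvature of $u^*g$, and by $S=\nabla\nu$ the shape operator. By \eqref{Heq} we have $\tr S=2H$. The eigenvalues of $S$ are written $H\pm q$ with $q\ge0$, so that the Gauss equation is
\begin{equation}\label{Gauss}
K=\sec_g(\nu^\perp)+H^2-q^2 .
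\end{equation}

\begin{Lm}\label{lmGB}
Every non-constant solution of \eqref{Heq} on $S^2$ is an $H$-sphere. For every $H$-surface, the zeros of $du$ are isolated, and $\nu$ and $K\,d\mu$ extend smoothly across them. If $\Sigma$ is closed and $\br(u)\ge0$ is the total branching order, then
\begin{equation}\label{GB}
\int_\Sigma K\,d\mu=2\pi\big(\chi(\Sigma)+\br(u)\big).
\end{equation}
\end{Lm}

\pf{Lemma \ref{lmGB}}
Extend $g$ and $\times$ complex bilinearly. Equation \eqref{Heq} becomes
\[
\nabla_{\bar z}u_z+iH(u)\,u_{\bar z}\times u_z=0 .
\]
Hence $\langle u_z,u_z\rangle\,dz^2$ is holomorphic, and it vanishes if $\Sigma=S^2$. Moreover $u_z$ is a holomorphic section of $u^*T\NN\otimes\mathbb C$ for the holomorphic structure defined by the operator $\nabla_{\bar z}+iH(u)u_{\bar z}\times$, see \cite{KoMa}. Near a zero of $du$ we can thus write $u_z=z^j\xi$ with $j\ge1$, where $\xi$ is smooth, nowhere zero, and satisfies $\langle\xi,\xi\rangle=0$. The real and imaginary parts of $\xi$ span a smooth extension of the oriented plane bundle $\nu^\perp$. The form $K\,d\mu$ is the curvature form of the connection induced on this bundle. Finally $du\colon T\Sigma\to\nu^\perp$ is complex linear and vanishes to order $j$ at the point considered. So $\nu^\perp$ has degree $\chi(\Sigma)+\br(u)$. \qed

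\medskip
Let $\be=(e_1,e_2,e_3)$ be a positive orthonormal frame on an open set $U\subset\NN$. Its connection form is the vector valued one-form $\Gamma$ defined by $\nabla_Xe_i=\Gamma(X)\times e_i$. On $u^{-1}(U)$ we define the \emph{Gauss map}
\[
G=\big(\langle\nu,e_1\rangle,\langle\nu,e_2\rangle,\langle\nu,e_3\rangle\big)
=\big(\sqrt{1-v^2}\cos\vartheta,\ \sqrt{1-v^2}\sin\vartheta,\ v\big)\in S^2 .
\]
If the frame is used to identify $T\NN$ with $\R^3$, then
\begin{equation}\label{dG}
dG(X)=SX-\Gamma(X)\times\nu .
\end{equation}
The area form of $S^2$ is $\sigma=d\vartheta\wedge dv$. The form $-(1+v)\,d\vartheta$ is a smooth primitive of $\sigma$ on $\{v<1\}$, and it vanishes at the south pole. Likewise $(1-v)\,d\vartheta$ is a smooth primitive of $\sigma$ on $\{v>-1\}$, and it vanishes at the north pole. On the part of $u^{-1}(U)$ where $v<1$ we set
\begin{equation}\label{omega}
\omega_{\be}=-(1+v)\,d\vartheta-\langle\nu,\Gamma\rangle .
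\end{equation}

\begin{Lm}\label{lmframe}
On $u^{-1}(U)$ one has $K\,d\mu=G^*\sigma-d\langle\nu,\Gamma\rangle$. In particular $d\omega_\be=K\,d\mu$ where $v<1$. If $\be'$ is obtained by rotating $\be$ about $e_3$ through an angle $\varphi\colon U\to\R/2\pi\Z$, then
\begin{equation}\label{rot}
\omega_{\be'}=\omega_\be+d\varphi .
\end{equation}
\end{Lm}

\pf{Lemma \ref{lmframe}}
Let $D=\nabla-\Gamma\times$ be the flat connection for which $\be$ is parallel, and let $\xi$ be a local unit section of $\nu^\perp\cong G^*TS^2$. Then
\[
K\,d\mu=-d\langle\nabla\xi,\nu\times\xi\rangle,\qquad
G^*\sigma=-d\langle D\xi,\nu\times\xi\rangle,\qquad
\langle\Gamma\times\xi,\nu\times\xi\rangle=\langle\nu,\Gamma\rangle .
\]
This gives the first assertion. For the rotated frame $v'=v$, $\vartheta'=\vartheta-\varphi$ and $\Gamma'=\Gamma+e_3\,d\varphi$. Hence $\omega_{\be'}-\omega_\be=(1+v)\,d\varphi-v\,d\varphi$. \qed

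\section{Foliations and the degree of the Gauss map}

In this section $H$ is any smooth function. A frame $\be$ on $U$ is called \emph{$H$-adapted} if the field $\bn=e_3$ satisfies
\[
\bn^\perp\ \text{ is integrable},\qquad \dv\bn=2H .
\]
In other words, $\bn$ is the unit normal of a foliation whose leaves have mean curvature $H$.

\begin{Lm}\label{lmtang}
Let $\be$ be $H$-adapted on $U$ and let $u\colon\Sigma\to U$ be an $H$-surface, with $\Sigma$ not necessarily compact. Then either $\nu\equiv\bn$, or the points where $\nu=\bn$ are isolated and $G$ has negative local degree at each of them.
\end{Lm}

\pf{Lemma \ref{lmtang}}
We work in a small coordinate disc around a point where $\nu=\bn$. This point may be a branch point. Put $e=e_1+ie_2$ and
\[
\zeta=\langle\nu,e\rangle=\langle\nu-\bn,e\rangle .
\]
Thus $\zeta$ represents $G$ in a positive chart at the north pole, and $|\nu-\bn|\le\sqrt2\,|\zeta|$ in the disc. We claim that
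\begin{equation}\label{CR}
|\partial_z\zeta|\le C|\zeta| .
\end{equation}
By continuity it is enough to prove this, with a uniform constant, at points where $du\ne0$.

Define $WY=\nabla_{Y-\langle Y,\bn\rangle\bn}\,\bn$. Since the frame is adapted, $W$ is a symmetric endomorphism of $T\NN$ with $W\bn=0$ and $\tr W=2H$. Let $P$ be the orthogonal projection onto $\nu^\perp$. For $X\in\nu^\perp$ both $\langle X,\bn\rangle$ and $\langle WX,\nu\rangle$ are $O(|\zeta||X|)$, and therefore
\[
\nabla_X\bn=PWX+O(|\zeta||X|).
\]
The endomorphism $S-PW$ of $\nu^\perp$ is symmetric, and its trace is $\langle W\nu,\nu\rangle=O(|\zeta|)$. If $Q$ denotes its trace-free part, we obtain
\begin{equation}\label{Qeq}
\nabla_j(\nu-\bn)=Q\,\partial_ju+O(|\zeta|),\qquad
\partial_j\zeta=\langle Q\,\partial_ju,e\rangle+O(|\zeta|)\qquad(j=1,2).
\end{equation}
Since $\nu$ is smooth, the first relation shows that $Y=Q\,\partial_1u$ is bounded. The symmetric trace-free map $Q$ anticommutes with $\nu\times$, and $\partial_2u=\nu\times\partial_1u$. Hence $Q\,\partial_2u=-\nu\times Y$. We also have $\langle\bn\times Y,e\rangle=i\langle Y,e\rangle$. So \eqref{Qeq} gives $\partial_2\zeta=-i\,\partial_1\zeta+O(|\zeta|)$, which is \eqref{CR}.

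By \eqref{CR} and the similarity principle \cite{Vek}, we can write $\bar\zeta=e^{s}f$ with $s$ continuous and $f$ holomorphic. Thus either $\zeta$ vanishes near the point, or the zero is isolated and $\zeta$ has negative degree there. It follows that the interior of $\{\nu=\bn\}$ is closed. Since $\Sigma$ is connected, the lemma is proved. \qed

\begin{Co}\label{cotang}
Let $\be$ be $H$-adapted on $U$, let $u\colon\Sigma\to\NN$ be an $H$-surface, and let $\Omega\subset u^{-1}(U)$ be a compact domain with smooth, possibly empty, boundary. If $v<1$ on $\partial\Omega$, then
\[
\int_\Omega K\,d\mu\le\int_{\partial\Omega}\omega_\be .
\]
\end{Co}

\pf{Corollary \ref{cotang}}
We may assume that $\Omega$ is connected. If $\nu\equiv\bn$ on $\Omega$, then $\partial\Omega=\emptyset$ and $G$ is constant, so both sides vanish by Lemma \ref{lmframe}. Otherwise $\{v=1\}\cap\Omega$ consists of finitely many interior points, at which $G$ has degrees $d_j<0$. The integral of $\omega_\be$ over a small positively oriented circle around the $j$-th point tends to $-4\pi d_j$. Stokes' theorem then yields
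\[
\int_\Omega K\,d\mu=\int_{\partial\Omega}\omega_\be+4\pi\sum_jd_j ,
\]
and the inequality follows. \qed

\pf{Theorem \ref{thLag}}
A closed oriented three-manifold is parallelizable, so $T\NN$ contains a trivial plane bundle. By theorems of J.~Wood \cite{Woo} and Thurston \cite{Thu1}, every co-oriented plane field on $\NN$ is homotopic to the tangent field of a smooth foliation. Hence there is a foliation of $\NN$ with trivial tangent bundle. On $S^3$ one may simply take the Reeb foliation.

Choose a global positive orthonormal frame with $e_1,e_2$ tangent to the leaves, and set
\[
\bn=e_3,\qquad H=\tfrac12\dv\bn,\qquad\alpha=-\iota_\bn vol_g .
\]
Then $|\alpha|\equiv1$, $d\alpha=-2H\,vol_g$, and the frame is $H$-adapted. By Lemma \ref{lmGB}, a non-constant critical point of $\LL$ on $S^2$ would be an $H$-sphere with $\int K\,d\mu\ge4\pi$. Corollary \ref{cotang} with $\Omega=S^2$ gives $\int K\,d\mu\le0$, a contradiction. \qed

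\section{Curvature estimates in a filled cusp}

In this section $H\equiv1$. Let $D_R$ be the closed disc of radius $R$, with polar coordinates $(r,\theta)$. We consider on $D_R\times\R$ a metric
\begin{equation}\label{metric}
g=dr^2+a(r)^2d\theta^2+b(r)^2dt^2 .
\end{equation}
Here $a$ is smooth and odd, with $a'(0)=1$ and $a>0$ on $(0,R]$, and $b$ is smooth, even and positive. These conditions make $g$ smooth on the axis. Let $T$ be the solid torus obtained as the quotient of $D_R\times\R$ by a screw motion
\begin{equation}\label{screw}
(r,\theta,t)\mapsto(r,\theta+\theta_0,t+t_0),\qquad t_0>0 .
\end{equation}
We put $E_\theta=\partial_\theta/a$ and $E_t=\partial_t/b$, and choose the sign of $\theta$ so that $(E_\theta,E_t,\partial_r)$ is positive. We also set
\begin{equation}\label{AV}
A=ab,\qquad V(r)=\int_0^rA,\qquad w=\frac{2V}{A},\qquad\kappa=\frac{A'}{2A}.
\end{equation}
The function $w$ is smooth and odd, and it satisfies
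\begin{equation}\label{wode}
w'=2-2\kappa w .
\end{equation}
We call $T$ a \emph{Reeb filling} if there are $0<r_0<r_1<r_2<R$ and $\lambda>1$ such that:
\begin{itemize}
\item[(F1)] $w^2+y^2=1$ on $[0,r_1]$ for some smooth function $y\ge0$, and $y=0$ on $[r_0,r_1]$;
\item[(F2)] $a'/a=b'/b=\kappa$ and $\kappa'\ge0$ on $[r_0,R]$;
\item[(F3)] $\kappa=\lambda$ on $[r_2,R]$, and $R-r_2\ge5/\sqrt{\lambda^2-1}$.
\end{itemize}
By \eqref{wode} and (F1), we have $\kappa=1$ and $A=2V$ on $[r_0,r_1]$. Since $(A-2V)'=2(\kappa-1)A$, condition (F2) gives
\begin{equation}\label{AgeV}
\kappa\ge1\quad\text{and}\quad A\ge2V\qquad\text{on }[r_0,R].
\end{equation}

\begin{Prop}\label{propmain}
Let $(\NN,g)$ be an oriented Riemannian three-manifold which contains a Reeb filling $T$, and assume that $\sec_g\le-1$ on $\NN\setminus T$. Then every closed $1$-surface $u\colon\Sigma\to\NN$ satisfies
\[
\chi(\Sigma)+\br(u)\le0 .
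\]
\end{Prop}

For the rest of the section we fix such a surface $u$. By Sard's theorem we can choose a regular value $\rho\in(r_0,r_1)$ of $r\circ u$. Set
\[
\Omega=u^{-1}\big(T\cap\{r\le\rho\}\big).
\]
This is a compact domain with smooth boundary, and $|\langle\nu,\partial_r\rangle|<1$ on $\partial\Omega$. The cases $\Omega=\emptyset$ and $\Omega=\Sigma$ are allowed.

On $T\cap\{r\ge r_0\}$ we use the frame $\be^0=(E_\theta,E_t,\partial_r)$. From now on $G$, $v$ and $\vartheta$ refer to this frame. In particular $v=\langle\nu,\partial_r\rangle$. By (F2) the metric is a warped product over flat tori in this region, and the connection form of $\be^0$ is
\begin{equation}\label{Gamma0}
\Gamma(X)=\kappa\,\partial_r\times X .
\end{equation}
For $X\in\nu^\perp$ we have $\langle\nu,\partial_r\times X\rangle=-dr(\nu\times X)$. Therefore
\begin{equation}\label{omega0}
\omega_{\be^0}=-(1+v)\,d\vartheta-\kappa\,{*dr} .
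\end{equation}

\subsection{The total curvature in the Reeb component}

\begin{Lm}\label{lminner}
One has
\[
\int_\Omega K\,d\mu\le-\int_{\partial\Omega}(1+v)\,d\vartheta .
\]
\end{Lm}

\pf{Lemma \ref{lminner}}
On $U=T\cap\{r<r_1\}$ consider the two unit vector fields
\[
\bn_\pm=w\,\partial_r\pm y\,E_t .
\]
They are smooth, because $w$ is odd and $y$ is even. The dual one-forms $w\,dr\pm yb\,dt$ involve only the two variables $r$ and $t$, so their kernels are integrable. Moreover $\dv\bn_\pm=(Aw)'/A=2$.

Away from the axis, $(E_\theta,\ \bn_\pm\times E_\theta,\ \bn_\pm)$ is a positive orthonormal frame, and it equals $\be^0$ for $r_0\le r<r_1$. The angle $\varphi=\theta-\theta_0t/t_0$ is invariant under \eqref{screw}. Let $\be^\pm$ be obtained by rotating this frame about $\bn_\pm$ through the angle $\mp\varphi$. Since $\bn_\pm\times E_\theta=wE_t\mp y\,\partial_r$, its first vector is
\[
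e_1^\pm=\big(\cos\varphi\,E_\theta+\sin\varphi\,\partial_r\big)+(y-1)\sin\varphi\,\partial_r\mp w\sin\varphi\,E_t .
\]
Each of the three terms extends smoothly across the axis, since $(r/a-1)/r^2$, $(y-1)/r^2$ and $w/r$ are smooth even functions. Thus $\be^+$ and $\be^-$ are $1$-adapted frames on the whole of $U$.

We apply Corollary \ref{cotang} to both frames. By \eqref{rot}, \eqref{omega0} and $\kappa(\rho)=1$ we get
\[
\int_\Omega K\,d\mu\le-\int_{\partial\Omega}(1+v)\,d\vartheta-\int_{\partial\Omega}{*dr}\mp\int_{\partial\Omega}d\varphi .
\]
The last term disappears when the two inequalities are averaged. Finally $\int_{\partial\Omega}*dr\ge0$, because the outward derivative of $r$ along $\partial\Omega$ is positive. \qed

\subsection{Point-wise estimates in the cusp region}

On $u^{-1}(T\cap\{r\ge r_0\})$ we introduce the functions
\begin{equation}\label{flux}
c=A(r)\,v-2V(r),\qquad m=1-\kappa v .
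\end{equation}
The function $c$ is the flux of the translation invariant $1$-surface which is tangent to $u$ at the given point. We shall need only the following computation.

\begin{Lm}\label{lmflux}
At every point where $r\ge r_0$ and $du\neq0$ one has
\begin{equation}\label{Ksigma}
K\le1-\kappa^2-q^2,\qquad G^*\sigma=(m^2-q^2)\,d\mu .
\end{equation}
If in addition $|v|<1$, then
\begin{equation}\label{key}
d\vartheta\wedge dc\le0,\qquad|d\vartheta\wedge dr|\le(|m|+q)\,d\mu .
\end{equation}
\end{Lm}

\pf{Lemma \ref{lmflux}}
By (F2), the sectional curvatures lie between $-\kappa'-\kappa^2$ and $-\kappa^2$. So the estimate for $K$ follows from \eqref{Gauss}. For $X\in\nu^\perp$ we have $(\partial_r\times X)\times\nu=vX$. Hence \eqref{dG} and \eqref{Gamma0} give
\[
dG=B:=S-\kappa v\,\mathrm{Id} .
\]
The endomorphism $B$ is symmetric, with eigenvalues $m\pm q$. This proves the formula for $G^*\sigma$.

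Suppose now that $|v|<1$. Let $(X_1,X_2)$ be the positive orthonormal basis of $\nu^\perp=T_GS^2$ which points in the directions of increasing $\vartheta$ and of increasing $v$. Put $B_{ij}=\langle BX_i,X_j\rangle$. The projection of $\partial_r$ onto $\nu^\perp$ is $\sqrt{1-v^2}\,X_2$, and so
\[
d\vartheta=\frac{\langle B\,\cdot\,,X_1\rangle}{\sqrt{1-v^2}},\qquad
dv=\sqrt{1-v^2}\,\langle B\,\cdot\,,X_2\rangle,\qquad
dr=\sqrt{1-v^2}\,\langle\,\cdot\,,X_2\rangle .
\]
It follows that $d\vartheta\wedge dr=B_{11}\,d\mu$, which gives the second estimate in \eqref{key}. Differentiating \eqref{flux} we find
\[
dc=A\,\big(dv+(2\kappa v-2)\,dr\big)=A\,\big(dv-(\tr B)\,dr\big).
\]
Consequently
\[
d\vartheta\wedge dc=A\,\big(\det B-B_{11}\tr B\big)\,d\mu=-A\,\big(B_{11}^2+B_{12}^2\big)\,d\mu ,
\]
and this form is non-positive. \qed

\subsection{The total curvature outside the Reeb component}

\begin{Lm}\label{lmouter}
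One has
\[
\int_{\Sigma\setminus\Omega}K\,d\mu\le\int_{\partial\Omega}(1+v)\,d\vartheta .
\]
\end{Lm}

\pf{Lemma \ref{lmouter}}
Let $\Omega'$ be the closure of $\Sigma\setminus\Omega$. We construct a smooth one-form $\beta$ on $\Omega'$ such that
\begin{equation}\label{betagoal}
\beta=-(1+v)\,d\vartheta\ \text{ along }\partial\Omega,\qquad K\,d\mu\le d\beta\ \text{ on }\Omega' .
\end{equation}
Since $\partial\Omega'=-\partial\Omega$, the lemma then follows from Stokes' theorem.

\step{Step 1: definition of $\beta$.}
On the compact set $\partial\Omega$ we have $c=A(\rho)(v-1)<0$. Choose $0<\delta<A(\rho)$ such that $c<-\delta$ on $\partial\Omega$. Let $\Theta\colon\R\to[0,1]$ be smooth and non-decreasing, with $\Theta=0$ on $(-\infty,-\delta]$ and $\Theta=1$ on $[-\delta/2,\infty)$.

Since $5/\sqrt8>\pi/2$, condition (F3) provides a smooth function $\gamma\colon[\rho,R]\to[0,\pi/2]$ with $\gamma=0$ on $[\rho,r_2]$, with $\gamma=\pi/2$ near $R$, and with
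\begin{equation}\label{gamma}
8(\gamma')^2\le\kappa^2-1\qquad\text{on }[\rho,R].
\end{equation}
We define
\begin{equation}\label{beta}
\beta=\cos^2\gamma(r)\,\big(2\Theta(c)-1-v\big)\,d\vartheta\qquad\text{on }\Omega'\cap u^{-1}(T),
\end{equation}
and $\beta=0$ on the rest of $\Omega'$. The first condition in \eqref{betagoal} holds by the choice of $\delta$.

We have to check that $\beta$ is smooth where $v=\pm1$. At a point where $v=1$ we have $c=A-2V\ge0$ by \eqref{AgeV}, so $\Theta(c)=1$ nearby. At a point where $v=-1$ we have $c\le-A(\rho)<-\delta$, so $\Theta(c)=0$ nearby. Hence
\begin{equation}\label{poles}
\beta=\cos^2\gamma\,(\pm1-v)\,d\vartheta\qquad\text{near }\{v=\pm1\},
\end{equation}
and this form is smooth.

\step{Step 2: the differential inequality.}
Outside $u^{-1}(T)$ we have $\beta=0$, and $K\le0$ by \eqref{Gauss}. Consider a point of $\Omega'\cap u^{-1}(T)$ where $du\ne0$. If $|v|<1$, then
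\[
d\beta=\cos^2\gamma\,\big(G^*\sigma-2\Theta'(c)\,d\vartheta\wedge dc\big)
+2\gamma'\sin\gamma\cos\gamma\,\big(2\Theta(c)-1-v\big)\,d\vartheta\wedge dr .
\]
We use Lemma \ref{lmflux} together with $\Theta'\ge0$ and $|2\Theta-1-v|\le2$. This gives an estimate which does not depend on $\delta$:
\begin{equation}\label{dbeta}
d\beta\ge\Big[(m^2-q^2)\cos^2\gamma-4|\gamma'|\big(|m|\cos\gamma+q\sin\gamma\big)\Big]\,d\mu .
\end{equation}
If $v=\pm1$, the form $(\pm1-v)\,d\vartheta$ vanishes at the point. Then \eqref{poles} gives $d\beta=\cos^2\gamma\,G^*\sigma$ there, and \eqref{dbeta} holds as well. From \eqref{Ksigma}, \eqref{dbeta} and \eqref{gamma} we conclude that
\begin{align*}
K\,d\mu-d\beta
&\le\Big[1-\kappa^2-m^2\cos^2\gamma-q^2\sin^2\gamma+4|\gamma'|\big(|m|\cos\gamma+q\sin\gamma\big)\Big]\,d\mu\\
&\le\big[1-\kappa^2+8(\gamma')^2\big]\,d\mu\ \le\ 0 .
\end{align*}
The inequality extends to the branch points by continuity. This proves \eqref{betagoal}. \qed

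\pf{Proposition \ref{propmain}}
Adding the inequalities of Lemmas \ref{lminner} and \ref{lmouter} gives $\int_\Sigma K\,d\mu\le0$. The conclusion follows from \eqref{GB}. \qed

\begin{Rm}
{\rm For mean curvature $H$ the function $w$ has to be replaced by $2HV/A$. The proof needs this function to be at most $1$ and to reach the value $1$. For a given metric it therefore applies to a single value of $H$, in agreement with Theorem \ref{thCZ}.}
\end{Rm}

\section{Main theorem}\label{secmain}

It remains to construct Reeb fillings with the right boundary torus and the right curvature bound. For the metric \eqref{metric} put $\tau=\frac12(a'/a-b'/b)$, so that
\begin{equation}\label{abode}
a'/a=\kappa+\tau,\qquad b'/b=\kappa-\tau .
\end{equation}
The curvature operator is diagonal in the coordinate planes, whose sectional curvatures are
\begin{equation}\label{curv}
-\frac{a''}a=-(\kappa+\tau)'-(\kappa+\tau)^2,\qquad
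-\frac{b''}b=-(\kappa-\tau)'-(\kappa-\tau)^2,\qquad
-\frac{a'b'}{ab}=\tau^2-\kappa^2 .
\end{equation}

\pf{Theorem \ref{thCMC}}
By scaling we may assume that $H=1$ and $k>1$. Fix $\lambda>1$ with $\lambda^2<k$. There are four steps.

\step{Step 1: the core.}
We start from a hyperbolic tube with a small cone angle and round off its axis. For $0<\varepsilon<1$ let
\[
f_\varepsilon(s)=\varepsilon s+(1-\varepsilon)\,\varepsilon^2\tanh(s/\varepsilon^2),\qquad
a_\varepsilon(r)=f_\varepsilon(\sinh r),\qquad b_\varepsilon(r)=\cosh r .
\]
The function $f_\varepsilon$ is odd and increasing, it is concave on $[0,\infty)$, and $f_\varepsilon'(0)=1$. In particular $sf_\varepsilon'(s)\le f_\varepsilon(s)$ for $s\ge0$. With $s=\sinh r$ we get
\[
a_\varepsilon''=f_\varepsilon''(s)\cosh^2r+sf_\varepsilon'(s)\le a_\varepsilon,\qquad
b_\varepsilon''=b_\varepsilon,\qquad
a_\varepsilon'b_\varepsilon'=sf_\varepsilon'(s)\cosh r\le a_\varepsilon b_\varepsilon .
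\]
So these functions define a smooth metric \eqref{metric} with sectional curvature at least $-1$.

Let $w_\varepsilon$ and $\tau_\varepsilon$ be the associated functions. Since $f_\varepsilon$ is increasing,
\[
w_\varepsilon(r)=\frac{2\int_0^{s}f_\varepsilon}{f_\varepsilon(s)\cosh r}\le2\tanh r<1\qquad\text{for }0<r\le\tfrac12 .
\]
As $\varepsilon\to0$, the functions $a_\varepsilon/\varepsilon$ converge to $\sinh r$, uniformly on $[0,\infty)$ and in $C^\infty_{loc}(0,\infty)$. Hence
\begin{equation}\label{limits}
w_\varepsilon\to\tanh r,\qquad
y_\varepsilon:=\sqrt{1-w_\varepsilon^2}\to\frac1{\cosh r},\qquad
\tau_\varepsilon\to\frac1{\sinh2r}\qquad\text{in }C^\infty_{loc}(0,\infty).
\end{equation}
In particular, for any $L\ge1$ and all sufficiently small $\varepsilon$, we have $0\le w_\varepsilon<1$ on $[0,L+2]$, and $y_\varepsilon$ is smooth on this interval.

\step{Step 2: the compact leaves.}
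Fix a smooth function $\psi\colon\R\to[0,1]$ which equals $1$ near $(-\infty,0]$ and $0$ on $[1,\infty)$. On $[0,L]$ we take $(a,b,y)=(a_\varepsilon,b_\varepsilon,y_\varepsilon)$. On $[L,L+2]$ we set
\[
y=\psi(r-L)\,y_\varepsilon,\qquad
\tau=\psi(r-L)\,\tau_\varepsilon,\qquad
w=\sqrt{1-y^2},\qquad
\kappa=\frac{2-w'}{2w},
\]
and we continue $a$ and $b$ by solving \eqref{abode}. By \eqref{wode}, they still agree with $a_\varepsilon$ and $b_\varepsilon$ near $r=L$. The definition of $\kappa$ means that $(Aw)'=2A$. Thus $w=2V/A$ on the whole of $(0,L+2]$, in accordance with \eqref{AV}. Put $r_0=L+1$ and $r_1=L+2$. Then (F1) holds, and on $[r_0,r_1]$ we have $\kappa=1$ and $\tau=0$.

By \eqref{limits},
\[
\lim_{L\to\infty}\ \limsup_{\varepsilon\to0}\ \Big(\|y\|_{C^2([L,L+2])}+\|\tau\|_{C^1([L,L+2])}\Big)=0 .
\]
The same is then true of $\|\kappa-1\|_{C^1([L,L+2])}$. In view of \eqref{curv} and $k>1$, we can fix $L$ so that, for all small $\varepsilon$, the sectional curvature is at least $-k$ on $\{r\le r_1\}$.

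\step{Step 3: the cusp.}
For $r\ge r_1$ we set $\tau=0$. We continue $\kappa$ smoothly, and independently of $\varepsilon$, in such a way that $0\le\kappa'\le k-\lambda^2$ and $\kappa=\lambda$ on $[r_2,\infty)$ for some $r_2>r_1$. The functions $a$ and $b$ are again given by \eqref{abode}. Condition (F2) holds, and by \eqref{curv} the sectional curvature remains at least $-k$. On $\{r\ge r_2\}$ the metric has the form
\begin{equation}\label{cusp}
dr^2+e^{2\lambda r}g_0,\qquad g_0\ \text{ flat}.
\end{equation}
Let $r_3=r_2+5/\sqrt{\lambda^2-1}$. We have $a(L)=O(\varepsilon)$, and $a'/a$ is bounded on $[L,r_3]$ uniformly in $\varepsilon$. Therefore
\begin{equation}\label{short}
a(r_3)\to0\qquad\text{as }\varepsilon\to0 .
\end{equation}

\step{Step 4: gluing to a knot complement.}
By R.~Myers \cite{Mye} and Thurston's hyperbolization theorem \cite{Thu2}, every closed, connected, oriented three-manifold $\NN$ contains a knot whose complement has a complete hyperbolic metric of finite volume. In $S^3$ one may take the figure-eight knot. Scale this metric to curvature $-\lambda^2$ and remove an open embedded cusp. We obtain a compact manifold $\NN_0$ whose boundary is a flat torus. Near the boundary the metric has the form \eqref{cusp}, with $r$ increasing into $\NN_0$. Let $\ell$ be the length of a closed geodesic of $\partial\NN_0$ in the class of the meridian of the knot.

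By \eqref{short} we can fix $\varepsilon$ so small that $2\pi a(r_3)\le\ell$. Since $a$ grows exponentially on $[r_2,\infty)$, there is $R\ge r_3$ with $2\pi a(R)=\ell$. Condition (F3) holds for this $R$.

The covering of $\partial\NN_0$ associated with the meridian is a flat cylinder of circumference $\ell$. We identify it isometrically with $\partial D_R\times\R$. Its deck group is generated by a translation $(\theta,t)\mapsto(\theta+\theta_0,t+t_0)$ with $t_0>0$, and we use these numbers in \eqref{screw}. The quotient $T$ is a Reeb filling, and $\partial T$ is identified isometrically with $\partial\NN_0$ in such a way that the meridian bounds a disc in $T$. Hence $\NN_0\cup T$ is diffeomorphic to $\NN$. On the two sides of the common boundary the metrics are adjacent pieces of the same cusp metric \eqref{cusp}, so they define a smooth metric $g$ on $\NN$.

We have $\sec_g\ge-k$ everywhere, and $\sec_g=-\lambda^2<-1$ outside $T$. Since $\chi(S^2)=2$, Proposition \ref{propmain} shows that $(\NN,g)$ contains no $1$-sphere. \qed

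\section{Homogeneous examples in higher dimensions}

\pf{Theorem \ref{thHom}}
In both cases $\NN$ carries a free isometric action of $S^1\times S^1$. On $S^3\times S^3$ we take the two Hopf actions. On $S^3\times T^{n-3}$ we take the Hopf action and the rotation of the first circle factor. The quotient map $\pi$ is a Riemannian submersion onto $S^2\times S^2$ in the first case and onto $S^2\times T^{n-4}$ in the second, with a product metric $\bar g$. Let $\eta_1,\eta_2$ be the one-forms dual to the two generators of the action. These generators are orthonormal, and
\[
g=\pi^*\bar g+\eta_1^2+\eta_2^2 .
\]
We take $\alpha=\eta_1\wedge\eta_2$. This form has norm one, and it is invariant under $U(2)\times U(2)$ and $U(2)\times T^{n-3}$ respectively. Completing the square gives
\begin{equation}\label{square}
\LL(u)=\frac12\int_{S^2}|d(\pi\circ u)|^2\,dvol+\frac12\int_{S^2}|\xi_u|^2\,dvol,\qquad
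\xi_u=u^*\eta_1-{*u^*\eta_2} .
\end{equation}

Let $u$ be a critical point, and let $\phi_1,\phi_2\in C^\infty(S^2)$. Acting on $u$ by $(e^{is\phi_1},e^{is\phi_2})$ leaves $\pi\circ u$ unchanged and adds $s(d\phi_1-*d\phi_2)$ to $\xi_u$. So $\xi_u$ is orthogonal to all exact and all co-exact one-forms. Since $H^1(S^2;\R)=0$, this means that $\xi_u=0$.

The last term of \eqref{square} therefore has vanishing first variation at $u$ in every direction. Every infinitesimal variation of $\pi\circ u$ lifts to one of $u$, so $\pi\circ u$ is harmonic, and so is each of its components. A component with values in a flat torus is constant. A component with values in $S^2$ is weakly conformal, and hence holomorphic or anti-holomorphic. It factors through $S^3$, so it has degree zero and is constant too.

Thus $u$ takes values in a single orbit of $S^1\times S^1$, and $u^*\eta_j=d\phi_j$ for two functions $\phi_1,\phi_2$ on $S^2$. The equation $\xi_u=0$ says that these are conjugate harmonic functions. They are constant, and so is $u$. \qed

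\appendix
\section{Proof of the compactness statements}

\pf{Corollary \ref{coComp}}
We use the blow-up argument of \cite{SaUh}. Let $u_j$ be maps from a fixed closed surface with bounded Dirichlet energy. Assume that they solve either \eqref{EL}, or \eqref{Heq} with constants $H_j\to H$, and that $M_j=\max|du_j|\to\infty$. Rescale $u_j$ by the factor $M_j$ in conformal coordinates centred at a maximum point. The rescaled maps have locally bounded gradients. By elliptic estimates a subsequence converges in $C^\infty_{loc}(\mathbb C)$ to a non-constant solution of the limiting equation with finite energy. Since a point has zero capacity, this is a weak solution on $S^2$, and it is smooth by \cite{Riv}.

In case ii) no such solution exists. Hence the gradients are uniformly bounded, and elliptic estimates give a smoothly convergent subsequence.

In case i) the spheres of index at most one are provided by Theorem \ref{thCZ}. Suppose that a sequence of $H_j$-spheres with $H_j\to H$ has a subsequence with bounded area, that is, with bounded Dirichlet energy. After composing with conformal dilations of $S^2$ we may assume that $M_j\ge j$. The argument above then produces an $H$-sphere, which contradicts Theorem \ref{thCMC}. \qed

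\end{document}
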